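\documentclass{article}
\usepackage[margin=1.125in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\F}{\mathbb F}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\supp}{\operatorname{supp}}

\title{Wedges, Nearly Orthogonal Vectors, and the Lov\'asz Theta Function}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct $N$-vertex graphs with independence number $O(\log^2N)$ and
Lov\'asz theta function $\Omega(N/\log N)$. This determines the worst-case gap
of the theta function up to one logarithmic factor, both for the independence
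number and for the chromatic number. We also show that, for large $d$, there are
$d^{\Omega(\sqrt k)}$ vectors in $\R^d$ among any $k+1$ of which two are
orthogonal. The previous bound in this problem of Erd\H{o}s was
$d^{\Omega(\log k/\log\log k)}$.
\end{abstract}

\section{Introduction}

This paper studies two problems about real vectors. Both problems
ask for a large family in which a prescribed inner product occurs
\emph{exactly} in every small subfamily.

The first problem concerns the Lov\'asz theta function \cite{Lov}. It satisfies
$\alpha(G)\le\vartheta(G)$ and $\vartheta(\overline G)\le\chi(G)$, where $\alpha$
is the independence number and $\chi$ is the chromatic number. How loose can
these bounds be on $N$ vertices? Both ratios are $O(N/\log^2N)$, and Feige
\cite{Fei} showed that both can reach $N/2^{O(\sqrt{\log N})}$. This left open
whether the worst ratio is $N/\mathrm{polylog}\,N$. We show that it is.

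\begin{theorem}\label{thm:theta}
For every sufficiently large $N$, there is an $N$-vertex graph $G$ with
$\alpha(G)=O(\log^2N)$ and $\vartheta(\overline G)=O(\log N)$. In particular,
\[
\frac{\vartheta(G)}{\alpha(G)}=\Omega\Big(\frac N{\log^3N}\Big)
\qquad\text{and}\qquad
\frac{\chi(G)}{\vartheta(\overline G)}=\Omega\Big(\frac N{\log^3N}\Big).
\]
\end{theorem}

The second problem was raised by Erd\H{o}s in the late 1980s (see
\cite{AS,HMMW}). It asks for the growth of the following quantity.

\begin{definition}
A set of nonzero vectors is \emph{$k$-nearly orthogonal} if any $k+1$ of its
members include an orthogonal pair. Let $\nu(d,k)$ be the largest size of such
a set in $\R^d$.
\end{definition}

\begin{theorem}\label{thm:orth}
There is an absolute constant $c>0$ such that, for all $k\ge1$,
\begin{enumerate}
\item $\nu(d,k)\ge d^{\,c\sqrt k}$ whenever $d\ge2^{\sqrt k}$;
\item $\nu(d,k)\ge d^{\,c\sqrt k/\log(2k)}$ whenever $d\ge k$.
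\end{enumerate}
Moreover, in the sets we construct, any two subsets of size $k+1$ have an
orthogonal pair with one vector in each.
\end{theorem}

Ramsey's theorem gives $\nu(d,k)=O_k(d^k)$. So the exponent of $d$ in
Erd\H{o}s's problem is $k^{\Theta(1)}$. We do not determine the power of $k$,
which lies between $1/2$ and $1$. Theorem~\ref{thm:orth} also gives a version of
Theorem~\ref{thm:theta} for bounded independence number.

\begin{corollary}\label{cor:theta}
There is an absolute constant $C$ such that, for every $k$ and all sufficiently
large $N$, some $N$-vertex graph has $\alpha(G)\le k$ and
$\vartheta(G)\ge N^{1-C/\sqrt k}$.
\end{corollary}

\paragraph{Organization}
We finish this section with earlier work and an outline of the method.
Section~\ref{sec:prelim} collects the results that we cite.
Section~\ref{sec:robust} builds two families of vectors in which an exact inner
product is frequent in all large subsets. Section~\ref{sec:sample} samples from
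these families and proves the results above.

\begin{table}[ht]
\centering
\renewcommand{\arraystretch}{1.35}
\begin{tabular}{l|c|c|c}
 & Earlier lower bound & This work & Upper bound\\\hline
$\max\vartheta(G)/\alpha(G)$, $\max\chi(G)/\vartheta(\overline G)$
 & $N/2^{O(\sqrt{\log N})}$ & $\Omega(N/\log^3N)$ & $O(N/\log^2N)$\\
$\nu(d,k)$, $k$ fixed
 & $d^{\Omega(\log k/\log\log k)}$ & $d^{\Omega(\sqrt k)}$ & $O(d^{(k+1)/3})$\\
$\max\vartheta(G)$ with $\alpha(G)\le k$, $k$ fixed
 & $N^{1-O(1/\log k)}$ & $N^{1-O(1/\sqrt k)}$ & $O(N^{1-2/(k+1)})$
\end{tabular}
\caption{Our bounds and the best earlier bounds known to us.}
\label{tab}
\end{table}

\subsection{Related work}

\paragraph{Prior work on the theta function}
The earlier lower bounds in the first and third rows of Table~\ref{tab} come
from Feige's randomized graph products \cite{Fei}. The upper bound in the third
row is due to Alon and Kahale \cite{AK}. The one in the first row follows from
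$\alpha(G)\le\vartheta(G)\le\chi(\overline G)$ and Erd\H{o}s's theorem that
$\chi(\overline G)/\alpha(G)=O(N/\log^2N)$ for every graph \cite{Erd}.

The work closest to Theorem~\ref{thm:theta} is that of Feige, Langberg and
Schechtman \cite{FLS}. They proved a gap of $N/\mathrm{polylog}\,N$ for the
\emph{vector chromatic number}. That relaxation is weaker than
$\vartheta(\overline G)$: it imposes an inequality on each edge where
$\vartheta(\overline G)$ imposes an equality.

\paragraph{Prior work on nearly orthogonal sets}
Rosenfeld \cite{Ros} proved $\nu(d,2)=2d$. The earlier lower bound in the
second row is due to Alon and Szegedy \cite{AS}, and Balla \cite{Bal} extended
it to the two-subset version. The upper bound is due to Balla, Letzter and
Sudakov \cite{BLS}. Over fields of a fixed positive characteristic, Haviv,
Mattheus, Milojevi\'c and Wigderson \cite{HMMW} obtained
$d^{\Omega(k/\log k)}$. They asked for progress on the much wider gap over $\R$.

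\subsection{Our approach}

We look for vectors on which one inner product occurs with probability at least
$\rho$ between \emph{any} two subsets of density $2^{-r}$. In a random sample of
$2^{\Omega(r)}$ such vectors, that inner product then occurs among every
$O(r/\rho)$ of them. This sampling scheme is not new. It underlies \cite{FLS}
and \cite{HMMW}, and the tensor products that go with it appear in
\cite{Fei,AS}. Our task is to supply real vectors for it, and for this we use
two ideas.

The first idea is to constrain only a total of many kernel values. Our kernel uses
a \emph{wedge}, a union of lines through a point, as in the wedge-lifted codes of
Hastings, Kanne, Li and Wootters \cite{HKLW}. Over $\R$, the sum of the indicators
of the lines in a wedge is a positive semidefinite kernel with small integer
values. We add up this kernel over $m^2$ planes and prescribe only the total.
This gives $\rho=\Omega(1/m)$ and $r=\Omega(m)$, and hence
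Theorem~\ref{thm:theta}. The analysis plays eigenvalue decay against
hypercontractivity, as Klartag and Regev \cite{KR} did for orthogonality on the
sphere. It would apply to other small integer kernels too.

The second idea is to obtain exact zeros by summing a character over the cosets
of a subgroup, and to pass to binary values by a trace. We apply it to additive
subgroups. Our vectors are the sign patterns of the quadratic forms on
$\F_2^m$, that is, of the traces of polynomials over $\F_{2^m}$ whose exponents
have binary weight one or two. Two such vectors are orthogonal as soon as their
product cancels on all cosets of one subgroup. We show that this gives
$\rho=1/8$ and $r=\Omega(m^2)$ in dimension $2^m$. This is the main technical
step. It uses the density-restoring partition of G\"o\"os, Pitassi and Watson
\cite{GPW}. It also needs a weak analogue, for quadratic forms, of the level
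inequalities for global sets in \cite{KMS,EKL}, which we prove from scratch.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation and basic definitions}

Logarithms are to base $2$, and graphs have no loops. For functions on a finite
$\F_2$-vector space $\Omega$, norms refer to the uniform probability measure,
and $\widehat f(\psi)=\E[f\psi]$ for a character $\psi:\Omega\to\{\pm1\}$. The
\emph{density function} of a nonempty $X\subseteq\Omega$ is
$(|\Omega|/|X|)\mathbf 1_X$.

\begin{theorem}[Hypercontractivity; see {\cite[Chapter 10]{OD}}]\label{thm:hyp}
Let $\Sigma$ be a finite set. Let $h:\Sigma^L\to\R$ be a sum of functions that
each depend on at most $j$ coordinates. Then, under the uniform measure,
$\|h\|_p\le(p|\Sigma|)^{j/2}\|h\|_2$ for every real $p\ge2$.
\end{theorem}

\begin{theorem}[Local limit theorem; see {\cite[Chapter VII]{Pet}}]\label{thm:llt}
Fix a bounded integer-valued random variable that takes both $0$ and $1$ with
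positive probability. Let its mean be $\mu$ and its variance $v$. Uniformly in
the integer $s$, the sum of $L$ independent copies equals $s$ with probability
$(2\pi vL)^{-1/2}e^{-(s-\mu L)^2/(2vL)}+o(L^{-1/2})$.
\end{theorem}

\subsection{The theta function}

\begin{fact}[\cite{Lov,KMSud}]\label{fact:theta}
Let $G$ have $N$ vertices. Then $\vartheta(G)\vartheta(\overline G)\ge N$.
Suppose further that each vertex is assigned a unit vector in $\R^d$.
\begin{enumerate}
\item If adjacent vertices have inner product exactly $-1/\kappa$, where
$\kappa>0$, then $\vartheta(\overline G)\le\kappa+1$.
\item If adjacent vertices have orthogonal vectors, then
$\vartheta(\overline G)\le d$.
\end{enumerate}
\end{fact}

\section{Robust graphs}\label{sec:robust}

Section~\ref{ssec:def} defines the property that we need.
Section~\ref{ssec:wedge} obtains it from wedges. Sections~\ref{ssec:coset}
and~\ref{ssec:pin} obtain it from quadratic forms, ending with
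Theorem~\ref{thm:quad}.

\subsection{Definition of robust graphs}\label{ssec:def}

\begin{definition}
A graph on $\Omega$ is \emph{$(\rho,r)$-robust} if, whenever
$X,Y\subseteq\Omega$ both have size at least $2^{-r}|\Omega|$, at least
$\rho|X||Y|$ pairs in $X\times Y$ are adjacent. The sets $X$ and $Y$ may overlap.
\end{definition}

\subsection{Robust graphs via wedges}\label{ssec:wedge}

Let $\tr:\F_8\to\F_2$ be the trace, and let $H=\ker\tr$, a set of four slopes.
For $z=(z_1,z_2)\in\F_8^2$, put
\[
w(z)=\#\{\sigma\in H: z_2=\sigma z_1\}.
\]
Thus $w$ is $4$ at the origin, $1$ on the other $28$ points of the wedge formed
by $H$, and $0$ elsewhere. Its mean is $1/2$. Define $u_z\in\{\pm1\}^{28}$ by
\[
u_z=\big((-1)^{\tr(\lambda(z_2+\sigma z_1))}\big)_{\sigma\in H,\ \lambda\in\F_8^\times}.
\]
Summing over $\lambda$ gives $\langle u_z,u_{z'}\rangle=8w(z-z')-4$.

\begin{definition}[Wedge graph]
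Let $m$ be a positive even integer and $L=m^2$. The graph $\Gamma_m$ has vertex
set $(\F_8^2)^L$. Vertices $x$ and $y$ are adjacent if
$\sum_{i=1}^Lw(x_i-y_i)=L/2-m$.
\end{definition}

\begin{observation}\label{obs:wedge}
The vectors $u_x=(u_{x_1},\dots,u_{x_L})$ lie in $\{\pm1\}^{28m^2}$, and
adjacent vertices satisfy $\langle u_x,u_y\rangle=-8m$.
\end{observation}

\begin{lemma}\label{lem:char}
For a character $\psi$ of $\F_8^2$ and $|\theta|\le\pi$, let
$\varphi_\theta(\psi)=\E_z\,e^{\mathrm i\theta w(z)}\psi(z)$. Then
$|\varphi_\theta(\psi)|\le e^{-a\theta^2}$, where $a=1/(64\pi^2)$. If $\psi$ is
nontrivial, then also $|\varphi_\theta(\psi)|\le|\theta|$.
\end{lemma}

\begin{proof}
The kernel of $\psi$ has at least $32$ points, so it contains a point with
$w=0$. It meets each line of the wedge in at least four points, so it contains
a point with $w=1$. Combining these two terms of the sum gives
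\[
|\varphi_\theta(\psi)|\le\frac{62+2\cos(\theta/2)}{64}\le1-\frac{\theta^2}{64\pi^2}.
\]
If $\psi$ is nontrivial, then $\varphi_0(\psi)=0$, and so
$|\varphi_\theta(\psi)|\le|\theta|\,\E w\le|\theta|$.
\end{proof}

\begin{theorem}\label{thm:wedge}
There is a constant $c_0>0$ such that $\Gamma_m$ is $(c_0/m,\,c_0m)$-robust for
all large even $m$.
\end{theorem}

\begin{proof}
Let $F$ be the indicator of $\{z:\sum_iw(z_i)=L/2-m\}$, and let $\mu=\E F$. By
Theorem~\ref{thm:llt}, $\mu=\Theta(1/m)$. For a character
$\psi=(\psi_1,\dots,\psi_L)$ we have
\[
\widehat F(\psi)=\frac1{2\pi}\int_{-\pi}^{\pi}
e^{-\mathrm i\theta(L/2-m)}\prod_{i=1}^L\varphi_\theta(\psi_i)\,d\theta .
\]
Suppose that at least $j$ of the $\psi_i$ are nontrivial, where $1\le j\le L/2$.
By Lemma~\ref{lem:char}, the integrand has absolute value at most
\[
|\theta|^je^{-aL\theta^2/2}\le\Big(\frac{2j}{eaL}\Big)^{j/2}e^{-aL\theta^2/4}.
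\]
The last factor has integral $O(1/m)$. So there is an absolute constant $A\ge1$
with
\begin{equation}\label{eq:eig}
|\widehat F(\psi)|\le\mu\,(A\sqrt j/m)^j .
\end{equation}

Put $J=\lfloor m/(4096A)\rfloor$. Let $X$ and $Y$ have density at least
$2^{-2J}$, and let $f$ and $f'$ be their density functions. Write $f^{=j}$ for
the part of the Fourier expansion of $f$ with exactly $j$ nontrivial components.
For $1\le j\le J$, apply H\"older's inequality and Theorem~\ref{thm:hyp} with
$p=2J/j$:
\[
\|f^{=j}\|_2^2=\E[f f^{=j}]\le2^{2J/p}\|f^{=j}\|_p
\le2^j(128J/j)^{j/2}\|f^{=j}\|_2 .
\]
Hence $\|f^{=j}\|_2^2\le(512J/j)^j$. Also $\|f\|_2^2\le4^J$, and both bounds
hold for $f'$ as well.

The fraction of adjacent pairs in $X\times Y$ is
$\sum_\psi\widehat F(\psi)\widehat f(\psi)\widehat{f'}(\psi)$. The trivial
character contributes $\mu$. We bound the rest by \eqref{eq:eig} and
Cauchy--Schwarz, taking $j=J$ for all levels above $J$. Its absolute value is at
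most
\[
\mu\sum_{j=1}^J\Big(\frac{512AJ}{m\sqrt j}\Big)^j
+\mu\Big(\frac{4A\sqrt J}m\Big)^J
\le\mu\Big(\frac17+\frac1{1024}\Big)<\frac\mu2 .
\]
So $\Gamma_m$ is $(\mu/2,2J)$-robust.
\end{proof}

\subsection{Robust graphs via cosets}\label{ssec:coset}

For an $\F_2$-vector space $V$, let $\cQ(V)$ be the space of polynomial
functions $Q:V\to\F_2$ of degree at most $2$ with $Q(0)=0$. Each $Q$ has an
alternating bilinear form
\[
B_Q(x,y)=Q(x+y)+Q(x)+Q(y).
\]
The \emph{radical} of $B_Q$ is the subspace $\{z:B_Q(z,\cdot)=0\}$. We associate
with $Q$ the real vector $v_Q=((-1)^{Q(x)})_{x\in V}$.

\begin{definition}[Witness]
A \emph{witness} for $P\in\cQ(V)$ is a vector $z$ in the radical of $B_P$ with
$P(z)=1$.
\end{definition}

If $z$ is a witness, then $P(x+z)=P(x)+1$ for all $x$. So $(-1)^P$ sums to zero
on every coset of $\{0,z\}$.

\begin{observation}\label{obs:wit}
If $Q+Q'$ has a witness, then $\langle v_Q,v_{Q'}\rangle=0$.
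\end{observation}

For the rest of this subsection, $n=\dim V$ is sufficiently large. For a
subspace $S\le V$, define the linear map
\[
\pi_S(Q)=\big(Q|_S,\ B_Q|_{S\times V}\big).
\]
Take a basis $b_1,\dots,b_n$ of $V$ whose first $s$ vectors span $S$. The
coefficients of $Q$ in this basis are the values $Q(b_i)$ and $B_Q(b_i,b_j)$,
and $\pi_S$ records those with an index at most $s$. Let $I(S)$ be the space of
linear functionals on $\cQ(V)$ that factor through $\pi_S$. Then
\begin{equation}\label{eq:dim}
\dim I(S)=sn-\binom s2,\qquad I(S+S')=I(S)+I(S').
\end{equation}

Fix a nonempty $X\subseteq\cQ(V)$ with density function $f$. We index characters
by linear functionals $M$, so that $\widehat f(M)=\E_{Q\in X}(-1)^{M(Q)}$ and
$|\widehat f(M)|\le1$. The conditional expectation of $f$ given $\pi_S$ is
\[
f_S=\sum_{M\in I(S)}\widehat f(M)(-1)^M .
\]
The next three lemmas assume that
\begin{equation}\label{eq:spread}
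f_S\le2^{n/400}\quad\text{pointwise, for every $S$ of dimension $2$.}
\end{equation}
By averaging, the same bound then holds when $\dim S=1$. Our aim is to show that
$f_S$ is close to $1$ for most $S$.

\begin{lemma}\label{lem:fresh}
Assume \eqref{eq:spread}. Let $M_0$ be a functional, and let $y\in V$ and
$\beta\in\F_2$ not both be zero. Put $M_x(Q)=M_0(Q)+B_Q(x,y)+\beta Q(x)$. If $x$
is uniform outside a fixed proper subspace of $V$, then
$\E_x|\widehat f(M_x)|\le2^{-n/5}$.
\end{lemma}

\begin{proof}
Let $Q,Q'$ be independent and uniform in $X$, and let $P=Q+Q'$. Put
$\zeta=3\cdot2^{-399n/400}$. Given $Q'$, a fixed $z\ne0$ lies in the radical of
$B_P$ for just two of the $2^n$ values of $\pi_{\langle z\rangle}(Q)$. By
\eqref{eq:spread}, this has probability at most $2\zeta/3$. So the radical has
expected density at most $\zeta$ in $V$.

For $x$ uniform in all of $V$,
\[
\E_x\widehat f(M_x)^2\le\E_P\big|\E_x(-1)^{B_P(x,y)+\beta P(x)}\big| .
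\]
If $\beta=0$, the right side is the probability that $y$ is in the radical,
which is at most $\zeta$. If $\beta=1$, square the inner average and write the
second variable as $x+z$. Averaging over $x$ kills every $z$ outside the
radical, so the square is at most the density of the radical. In both cases the
right side is at most $\zeta^{1/2}$. Thus $\E_x|\widehat f(M_x)|\le\zeta^{1/4}$.
Conditioning $x$ to avoid a proper subspace costs a factor of at most $2$, and
$2\zeta^{1/4}\le2^{-n/5}$.
\end{proof}

For $g\in GL(V)$, write $(gM)(Q)=M(Q\circ g)$. Then $gI(S)=I(gS)$.

\begin{lemma}\label{lem:orbit}
Assume \eqref{eq:spread}. Let $S_1,\dots,S_p$ be $2$-dimensional subspaces whose
sum has dimension $2p-e$, and let $M_i\in I(S_i)$ be nonzero. For uniform
$g\in GL(V)$,
\[
\E_g\prod_{i=1}^p|\widehat f(gM_i)|\le2^{-n(p-e)/20}.
\]
\end{lemma}

\begin{proof}
Let $\supp M$ be the smallest subspace $U$ such that $M(Q)$ depends only on
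$Q|_U$. This is well defined: if $U$ and $U'$ both have the property, then a
basis adapted to both shows that $U\cap U'$ has it too.

If $x_1,x_2$ is a basis of $S_i$, then $M_i$ has the form
\[
M_i(Q)=\beta_1Q(x_1)+\beta_2Q(x_2)+B_Q(x_1,y_1)+B_Q(x_2,y_2).
\]
So $\dim\supp M_i\le4$. Also, $\supp M_i$ contains a nonzero vector
$z_i\in S_i$. Otherwise, take a basis adapted to $S_i\oplus\supp M_i$. Each
coefficient used by $M_i$ would have an index in $S_i$ and all its indices in
$\supp M_i$, which forces $M_i=0$.

The sum map $\bigoplus_iS_i\to V$ has a kernel of dimension $e$, so the $z_i$
span at least $p-e$ dimensions. Hence the chain
$U_i=\supp M_1+\dots+\supp M_i$ grows strictly at no fewer than $(p-e)/4$
indices $i$.

Choose a basis $b_1,\dots,b_n$ of $V$ adapted to this chain. Suppose the chain
grows at $i$, and let $l=\dim U_i$. Then $\supp M_i$ lies in
$\langle b_1,\dots,b_l\rangle$ but not in $U=\langle b_1,\dots,b_{l-1}\rangle$.
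Therefore
\[
M_i(Q)=M_0(Q)+B_Q(b_l,y)+\beta Q(b_l),
\]
where $\supp M_0\le U$, $y\in U$ and $(y,\beta)\ne(0,0)$.

Reveal $gb_1,gb_2,\dots$ in order. Before step $l$, both $gM_0$ and $gy$ are
known, and $gb_l$ is uniform outside $gU$. Step $l$ determines
$|\widehat f(gM_i)|$, whose conditional mean is at most $2^{-n/5}$ by
Lemma~\ref{lem:fresh}. Different indices of growth have different values of $l$,
and all remaining factors are at most $1$.
\end{proof}

\begin{lemma}\label{lem:level}
Assume \eqref{eq:spread}, and assume that $X$ has density at least
$2^{-n^2/10^6}$. For $s\in\{1,2\}$ and a uniform $s$-dimensional subspace $S$,
\[
\E_S\|f_S-1\|_2^2\le2^{-n/500}.
\]
\end{lemma}

\begin{proof}
The norm $\|f_S-1\|_2$ can only increase when $S$ grows, so it suffices to treat
$s=2$. Let $\eta$ be the left side and put $h=\E_S(f_S-1)$. Then
$\eta=\E_{Q\in X}h(Q)$. Fix an even integer $p$ with $n/400\le p\le n/200$. By
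Jensen's inequality,
\begin{equation}\label{eq:moment}
\eta^p\le2^{n^2/10^6}\,\E[h^p],
\qquad
\E[h^p]=\E_{S_1,\dots,S_p}\E_{Q\in\cQ(V)}\prod_{i=1}^p\big(f_{S_i}(Q)-1\big).
\end{equation}
We split the last expectation according to $e=2p-\dim\sum_iS_i$.

First consider $e>p/100$. Generate each $S_i$ from a uniform pair of linearly
independent vectors. Each of these $2p$ vectors falls in the span of the earlier
ones with conditional probability at most $2^{2p+1-n}$. So
\[
\Pr[e>p/100]\le2^{2p}\big(2^{2p+1-n}\big)^{p/100}\le2^{-np/200}.
\]
By \eqref{eq:spread}, the product has absolute value at most $2^{np/400}$. These
tuples therefore contribute at most $2^{-np/400}$.

Now fix a tuple with $e\le p/100$. The inner expectation equals
$\sum\prod_i\widehat f(M_i)$, where the sum is over nonzero $M_i\in I(S_i)$ with
$\sum_iM_i=0$. By \eqref{eq:dim}, the sum map on $\bigoplus_iI(S_i)$ has a kernel
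of dimension
\[
p(2n-1)-(2p-e)n+\binom{2p-e}2\le en+2p^2\le np/50 .
\]
So there are at most $2^{np/50}$ terms. Replacing $(S_i)$ by $(gS_i)$ preserves
both $e$ and the distribution of the tuple, so we may average each term over $g$.
By Lemma~\ref{lem:orbit}, these tuples contribute at most
$2^{np/50-0.99np/20}\le2^{-np/40}$.

Altogether $\E[h^p]\le2^{1-np/400}$. Since $p\ge n/400$, \eqref{eq:moment} gives
$\eta\le2^{1+n/2500-n/400}\le2^{-n/500}$.
\end{proof}

\subsection{Finding a witness}\label{ssec:pin}

From now on $V=\F_2^m$, with $m$ sufficiently large. A dense set need not satisfy
\eqref{eq:spread}. We first handle sets that satisfy it relative to a subspace,
and then reduce to that case.

\begin{definition}[Pinned and spread sets]
Let $W\le V$. A nonempty $X\subseteq\cQ(V)$ is \emph{$W$-pinned} if $\pi_W$ is
constant on $X$. Its \emph{deficiency} is
\[
D_W(X)=\log\big(|\ker\pi_W|/|X|\big)\ge0 .
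\]
For $W'\ge W$, a \emph{$W'$-class} of $X$ is a nonempty intersection of $X$ with
a fiber of $\pi_{W'}$. Such a class $X'$ is \emph{heavy} if
\[
\dim W'=\dim W+2\quad\text{and}\quad D_{W'}(X')<D_W(X)-m/800 .
\]
We call $X$ \emph{spread} if it has no heavy class.
\end{definition}

\begin{lemma}\label{lem:second}
Let $\dim W\le m/2000$. Let $X$ and $Y$ be $W$-pinned and spread, each with
deficiency at most $m^2/(4\cdot10^6)$. For uniform $(Q,Q')\in X\times Y$, the
form $P=Q+Q'$ has a witness with probability at least $1/4$.
\end{lemma}

\begin{proof}
Write $V=W\oplus V'$ and $n=\dim V'$. Restriction to $V'$ maps each fiber of
$\pi_W$ bijectively onto $\cQ(V')$. Let $f$ and $f'$ be the density functions of
the images of $X$ and $Y$. For $S\le V'$, the value of $f_S$ on a
$(W\oplus S)$-class $X'$ of $X$ is $2^{D_W(X)-D_{W\oplus S}(X')}$. Since
$n\ge m/2$, Lemma~\ref{lem:level} applies to $f$, and likewise to $f'$.

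Put $\varepsilon_S=\|f_S-1\|_2\|f'_S-1\|_2$. By Cauchy--Schwarz, $\varepsilon_S$
has average at most $2^{-n/500}$ over the subspaces of $V'$ of dimension $1$, and
over those of dimension $2$. Let $\xi$ be in the image of $\pi_S$ on $\cQ(V')$.
Fourier inversion on $I(S)$ gives
\begin{equation}\label{eq:hit}
\Big|\,|I(S)|\cdot\Pr\big[\pi_S(P|_{V'})=\xi\big]-1\Big|\le\varepsilon_S .
\end{equation}
Here $|I(S)|=2^n$ in dimension $1$, and $|I(S)|=2^{2n-1}$ in dimension $2$. Note
also that $|W|^22^{-n/500}=o(1)$.

Since $\pi_W(P)$ is constant, so are the subspaces
\[
K=\{z\in V:B_P(z,W)=0\},\qquad W_1=\{z\in W:B_P(z,V)=0\}.
\]
We have $W_1\le K$ and $\dim K=n+\dim W_1$. Fix a complement $K'$ of $W_1$ in
$K$, so that $\dim K'=n$. Let $Z$ count the witnesses for $P$ in $K'\setminus W$.

\emph{First moment.}
Write $z\in K'\setminus W$ as $z=u+x$, with $u\in W$ and $0\ne x\in V'$. Then $z$
is a witness if and only if
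\[
B_P(x,y)=B_P(u,y)\ \text{ for all }y\in V',
\qquad P(x)=1+P(u)+B_P(u,x).
\]
The right sides are constant, so these equations prescribe
$\pi_{\langle x\rangle}(P|_{V'})$. The image of $\pi_{\langle x\rangle}$ allows
either value at $x$, together with any linear functional that vanishes at $x$.
Since $B_P(u,x)=B_P(u,z)=0$, the prescribed value is in the image. Each $x$
arises from at most $|W|$ vectors $z$. By \eqref{eq:hit},
\[
\big|\E Z-2^{-n}|K'\setminus W|\big|\le|W|\,2^{-n/500},
\]
and hence $\E Z=1+o(1)$.

\emph{Second moment.}
Take distinct $z=u+x$ and $z'=u'+x'$ in $K'\setminus W$. If $x=x'$, they cannot
both be witnesses, because $z+z'$ would then be a nonzero vector of
$K'\cap W_1$. Otherwise $S=\langle x,x'\rangle$ has dimension $2$, and at most
one value of $\pi_S(P|_{V'})$ makes both of them witnesses. By \eqref{eq:hit},
this has probability at most $2^{1-2n}(1+\varepsilon_S)$. Summing over $z$ and
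$z'$ gives
\[
\E[Z(Z-1)]\le2+2|W|^22^{-n/500}=2+o(1).
\]
Therefore $\Pr[Z>0]\ge(\E Z)^2/\E[Z^2]\ge1/3-o(1)$.
\end{proof}

\begin{theorem}\label{thm:quad}
Join $Q,Q'\in\cQ(\F_2^m)$ when the vectors $v_Q,v_{Q'}\in\{\pm1\}^{2^m}$ are
orthogonal. For all large $m$, this graph is $(1/8,\ m^2/10^8)$-robust.
\end{theorem}

\begin{proof}
Let $r=m^2/10^8$, let $X$ and $Y$ have density at least $2^{-r}$, and draw
$(Q,Q')$ uniformly from $X\times Y$. Starting with $W=0$, we shrink $X$ and $Y$
and enlarge $W$ in rounds. Between rounds both sets are $W$-pinned. Given the
history, $(Q,Q')$ is always uniform on the current $X\times Y$.

To \emph{peel} a set, remove a heavy class of the current remainder, by a fixed
rule, until the remainder is empty or spread. This partitions the set. A round
goes as follows.
\begin{enumerate}
\item If $\dim W>m/2000$, stop.
\item Peel $X$, and replace $X$ by the part containing $Q$. If this part was
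removed as a $W'$-class, replace $Y$ by its $W'$-class containing $Q'$, set
$W=W'$, and start a new round.
\item Otherwise $X$ is now spread. Perform step 2 with the roles of $X$ and $Y$
exchanged. If $Q'$ also lands in the spread remainder, stop.
\end{enumerate}

We track $\Phi=D_W(X)+D_W(Y)$, which is initially at most $2r$. Suppose that
peeling gives parts of relative sizes $p_1,p_2,\dots$, in order of removal, with
the spread remainder last. Passing to part $i$ raises the deficiency by at most
$\log(1/\sum_{j\ge i}p_j)$. For a removed class, whose deficiency is measured
with respect to $W'$, we may subtract $m/800$ from this bound. Moreover,
\[
\sum_ip_i\log\frac1{\sum_{j\ge i}p_j}\le\int_0^1\log\frac1u\,du<2 .
\]
Splitting the other set into its $W'$-classes does not raise its expected
deficiency. Indeed, the entropy of the class is at most
$\log(|\ker\pi_W|/|\ker\pi_{W'}|)$.

Let $\tau$ be the number of times $W$ is enlarged. It is bounded, and there are
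$\tau+1$ rounds. Each round peels at most twice, so at the end
\[
\E\Phi+\frac m{800}\,\E\tau\le2r+4(\E\tau+1).
\]
For large $m$ this gives $\E[\Phi+m\tau/1000]\le2r+4$. By Markov's inequality,
with probability at least $1/2$ we have
\[
\Phi+m\tau/1000\le m^2/(4\cdot10^6).
\]
In that event $\dim W=2\tau\le m/2000$, so the process stopped in step 3, and
Lemma~\ref{lem:second} applies to the final sets. Thus $Q+Q'$ has a witness with
probability at least $1/8$. Observation~\ref{obs:wit} completes the proof.
\end{proof}

\section{Sampling from robust graphs}\label{sec:sample}

It remains to pass from robust graphs to graphs with no large independent set.
The next lemma is a form of the counting argument of Alon and R\"odl \cite{AR},
whose two-subset version appears in \cite{HMMW}.

\begin{lemma}\label{lem:sample}
Consider a $(\rho,r)$-robust graph on $\Omega$ with $r\ge4$, and let
$s=2\lceil r/\rho\rceil$. Let $t$ and $N$ be positive integers with
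$N<2^{rt/8}$. Then there are $x^1,\dots,x^N\in\Omega^t$ with the following
property. For any $I,J\subseteq[N]$ of size at least $2s$, there are $i\in I$,
$j\in J$ and $l\in[t]$ such that $x^i_l$ and $x^j_l$ are adjacent.
\end{lemma}

\begin{proof}
Draw $a_1,b_1,\dots,a_s,b_s$ independently and uniformly from $\Omega$. We bound
the probability that no $a_i$ is adjacent to any $b_j$.

Call a set \emph{large} if it has density at least $2^{-r}$. Let $Y_i$ be the set
of vertices adjacent to none of $a_1,\dots,a_{i-1}$. If $Y_i$ is large, let $X_i$
be the set of vertices with fewer than $\rho|Y_i|$ neighbors in $Y_i$. By
robustness, $X_i$ is not large. Call step $i$ \emph{rare} if $Y_i$ is large and
$a_i\in X_i$, or if $Y_i$ is not large and $b_i\in Y_i$. Given the earlier steps,
each step is rare with probability at most $2^{-r}$.

Suppose that no $a_i$ is adjacent to any $b_j$. Then $b_i\in Y_i$ for all $i$. So
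at each step that is not rare, $Y_i$ is large and
$|Y_{i+1}|\le(1-\rho)|Y_i|$. There are at most $s/2$ such steps, since
$(1-\rho)^{s/2}<2^{-r}$. Thus at least $s/2$ steps are rare, which has
probability at most $2^s2^{-rs/2}\le2^{-rs/4}$.

Now choose $x^1,\dots,x^N$ independently and uniformly. Two given disjoint index
sets of size $s$ have no adjacency in any coordinate with probability at most
$2^{-rst/4}$. Since $N^{2s}2^{-rst/4}<1$, some outcome has no such pair of index
sets. Finally, any two sets of size at least $2s$ contain disjoint subsets of
size $s$.
\end{proof}

We restate the first theorem before proving it.

\medskip\noindent\textbf{Theorem~\ref{thm:theta}} (restated)\textbf{.}
\emph{For every sufficiently large $N$, there is an $N$-vertex graph $G$ with
$\alpha(G)=O(\log^2N)$ and $\vartheta(\overline G)=O(\log N)$. Both
$\vartheta(G)/\alpha(G)$ and $\chi(G)/\vartheta(\overline G)$ are
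$\Omega(N/\log^3N)$.}

\begin{proof}
Let $m$ be the least even integer with $c_0m>8\log N$. By
Theorem~\ref{thm:wedge}, Lemma~\ref{lem:sample} applies to $\Gamma_m$ with $t=1$.
Let $G$ be the graph on $[N]$ that joins $i$ and $j$ when $x^i$ and $x^j$ are
adjacent. Taking $I=J$ gives $\alpha(G)<2s=O(m^2)$.

By Observation~\ref{obs:wedge}, the normalized vectors $u_{x^i}$ have inner
product exactly $-2/(7m)$ on every edge. Fact~\ref{fact:theta} gives
$\vartheta(\overline G)\le1+7m/2$. The two ratios follow from
$\vartheta(G)\ge N/\vartheta(\overline G)$ and $\chi(G)\ge N/\alpha(G)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:orth}]
For bounded $k$, the standard basis suffices once $c$ is small. So let $k$ be
large.

Suppose we have a $(\rho,r)$-robust graph and nonzero vectors $v_x\in\R^R$,
with $2\le R\le d$, such that adjacent vertices have orthogonal vectors. Suppose
also that $s=2\lceil r/\rho\rceil$ satisfies $2s\le k$ and $4s\le2^{r/16}$. Put
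\[
t=\lfloor\log d/\log R\rfloor\ge\frac{\log d}{2\log R},
\qquad N=\lceil2^{rt/8}\rceil-1 .
\]
Take $x^1,\dots,x^N$ from Lemma~\ref{lem:sample}, and form the nonzero vectors
\[
v_{x^i_1}\otimes\dots\otimes v_{x^i_t}\in\R^{R^t}\subseteq\R^d .
\]
Inner products multiply under tensor products. So any two index sets of size at
least $2s$ have an orthogonal pair between them. In particular, no vector occurs
$2s$ times. The set of distinct vectors has the required two-subset property,
and its size is at least
\[
N/(2s)\ge2^{rt/16}\ge d^{\,r/(32\log R)}.
\]

For part 1, use Theorem~\ref{thm:quad} with $m=\lfloor\sqrt k\rfloor$. Here
$R=2^m\le d$, $r=m^2/10^8$ and $s=2\lceil8r\rceil$. The conditions on $s$ hold
for large $k$, and $r/\log R=\Omega(\sqrt k)$.

For part 2, use Theorem~\ref{thm:wedge} with the vectors
$(u_x,\sqrt{8m})\in\R^{28m^2+1}$. By Observation~\ref{obs:wedge}, adjacent
vertices have orthogonal vectors. Here $r=c_0m$ and $s=2m^2$. Let $m$ be the
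largest even integer with $28m^2+1\le k$. The conditions again hold, and
$r/\log R=\Omega(\sqrt k/\log k)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:theta}]
Let $d=\lceil N^{1/(c\sqrt k)}\rceil$. For large $N$, Theorem~\ref{thm:orth}
gives a $k$-nearly orthogonal set of $N$ vectors in $\R^d$. Let $G$ join the
orthogonal pairs. Then $\alpha(G)\le k$, and Fact~\ref{fact:theta} gives
$\vartheta(G)\ge N/d\ge N^{1-2/(c\sqrt k)}$.
\end{proof}

\section{Conclusion}

We have shown that the worst-case gap of the theta function is
$N/\log^{\Theta(1)}N$, and that the exponent in Erd\H{o}s's problem on nearly
orthogonal vectors grows polynomially with $k$. Two questions remain.

\begin{enumerate}
\item Where between $N/\log^3N$ and $N/\log^2N$ is the largest ratio
$\vartheta(G)/\alpha(G)$? Our extra logarithm is the cost of hitting one exact
total in the wedge graph.
\item Is $\nu(d,k)\ge d^{\,k^{1/2+\varepsilon}}$ for some $\varepsilon>0$, all
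large $k$, and $d$ large in terms of $k$? It would suffice to find
$(\Omega(1),m^{2+\delta})$-robust orthogonality graphs in dimension $2^m$, for
some $\delta>0$.
\end{enumerate}

\end{document}
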